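\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\U{{\mathrm U}}
\def\SU{{\mathrm{SU}}}
\def\Fl{{\mathrm{Fl}}}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}
\def\Re{\operatorname{Re}}
\def\Ent{\operatorname{Ent}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\m{\mathfrak m}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\sH{\mathsf H}
\def\sS{\mathsf S}
\def\eps{\varepsilon}
\def\geq{\geqslant}
\def\leq{\leqslant}

\title{Complex transport on flag manifolds and application to the master field on spheres with holes}
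\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $k$ randomly rotated Hermitian matrices of size $N$ with given spectra, conditioned to sum to zero up to a Gaussian noise of variance $T$. We prove that their joint noncommutative distribution converges for every $T>0$, with deviations exponentially unlikely at speed $N^2$. Two of the limiting spectra are arbitrary, and the others are assumed to have no gap. For $k\geq3$ this model is not convex, its interaction graph has cycles, and it has no small parameter. We deduce that all Wilson loops of the $\U(N)$ Yang--Mills measure converge on a pair of pants, and on a sphere with any number of holes, with prescribed boundary holonomies, when the area and the boundary angles are below a universal threshold. The proof rests on a transport theorem obtained from Bergman kernels and on a Liouville theorem in free probability.
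\end{abstract}

\section{Introduction}

\subsection{Yang--Mills measure with boundary conditions}

Singer \cite{Sin} asked whether the Wilson loops of two-dimensional Yang--Mills theory with structure group $\U(N)$ have a deterministic limit as $N\to\infty$, called the \emph{master field}. The answer is now known on the plane and on every closed orientable surface. This paper is about the pieces from which surfaces are glued: spheres with holes, along whose boundaries the holonomy is prescribed.

Let $\Sigma$ be a sphere with $k$ holes and area $T$, and attach a conjugacy class $C_i\subset\U(N)$ to the $i$-th boundary component. Take a finite graph on $\Sigma$ which contains the boundary and whose faces are disks of areas $t_1,\ldots,t_m>0$. By \cite[\S2.4]{Lev1}, the holonomy $H_\ell$ of a loop $\ell$ of this graph is, up to conjugation, a word in the holonomies $c_1,\ldots,c_k,l_1,\ldots,l_m$ of lassos around the holes and the faces. For a suitable labelling they satisfy $c_1\cdots c_kl_1\cdots l_m=1$, and their distribution under the Yang--Mills measure is
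\begin{equation}\label{eq:YM}
\frac1{Z_N}\prod_{j=1}^mp_{t_j}(l_j)\prod_{i=1}^kdc_i\prod_{j=1}^{m-1}dl_j,\qquad Z_N=\int p_T(c_1\cdots c_k)\prod_{i=1}^kdc_i.
\end{equation}
Here $dc_i$ and $dl_j$ are the invariant probability measures on $C_i$ and $\U(N)$, and $p_t$ is the heat kernel for the inner product $\langle X,X'\rangle=N\Re\Tr(X^*X')$. The \emph{Wilson loop} is $\tr(H_\ell)$, where $\tr=\frac1N\Tr$.

On a closed surface of positive genus, the character expansion is dominated by almost flat highest weights \cite{Lem}. Here it reads $Z_N=\sum_\lambda e^{-Tc_2(\lambda)/2}d_\lambda^{2-k}\prod_i\chi_\lambda(C_i)$. This sum oscillates, and it can be as small as $e^{-cN^2}$ although the trivial representation contributes $1$. We will not use it.

\subsection{The Horn ensemble}

The Lie algebra version of \eqref{eq:YM} is the following. Fix $R>0$ and, for $1\leq i\leq k$, a spectrum $R\geq\alpha^i_1\geq\cdots\geq\alpha^i_N\geq-R$. Let $Y$ be the set of $k$-tuples $A=(A_1,\ldots,A_k)$ of Hermitian matrices with these spectra, and let $\m$ be its $\U(N)^k$-invariant probability measure. We write $|\cdot|$ for the norm of $\langle\cdot,\cdot\rangle$ on matrices or tuples, and $\|\cdot\|$ for the operator norm. The \emph{Horn ensemble} is the probability measure
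\begin{equation}\label{eq:Horn}
\P\propto e^{-H}\m,\qquad H(A)=\frac1{2T}|M(A)|^2,\qquad M(A)=A_1+\cdots+A_k.
\end{equation}
For $k=3$, the pair $(A_1,A_2)$ consists of two independent randomly rotated matrices, conditioned on the spectrum of $A_1+A_2+\sqrt T\,\mathrm{GUE}$ being $-\alpha^3$.

In all asymptotic statements, the empirical measure of $\alpha^i$ converges to a measure $\mu_i$, with nonincreasing quantile function $q_i:[0,1]\to[-R,R]$. We say that $q_i$ is \emph{regular} at $x_0\in(0,1)$ if, for some $K$,
\begin{equation}\label{eq:reg}
|q_i(x)-q_i(x_0)|\leq K|x-x_0|,\qquad\forall x\in[0,1].
\end{equation}
We call $\mu_i$ \emph{gapless} if $q_i$ is regular at every point of $(0,1)$. For instance, any density which is continuous and positive on an open interval, and zero outside it, is gapless.

\subsection{Main results}

Our first result holds at finite $N$. The space $Y$ is a K\"ahler manifold. A smooth real function $\psi$ on $Y$ has a complex Hessian $\sH\psi$, and it deforms the moment map $A$ into a tuple $A^\psi$ of Hermitian matrices. Both are made explicit in Section \ref{sec:calc}. For a probability measure $\nu=f\m$ with $f$ smooth and positive, let $\mathcal I(\nu)=\int|\nabla\log f|^2d\nu$, where the gradient is taken on $\U(N)^k$.

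\begin{theorem}\label{thm:transport}
Assume that the $\alpha^i_a$ are rational. Let $\psi:Y\to\R$ be smooth and invariant under simultaneous conjugation, and let $\mathcal I(\nu)\leq C_1N^2$. Set
\[
\cC=\{1+\sH\psi>0\}\cap\Big\{\psi\leq\int\psi\,d\nu+C_2N^2\Big\},
\]
where $C_2$ is a large constant depending only on $k,R,C_1$. There are $Y$-valued random variables $A$ and $B$ such that $A$ has law $\m$, the law of $B$ is at most $\mathbf 1_\cC\det(1+\sH\psi)\,\m$, and
\[
\E[B^\psi\mid A]=A,\qquad M(B^\psi)=M(A)\quad\text{almost surely.}
\]
\end{theorem}

Since $\log\det$ is concave and $H$ is convex in $M$, this coupling replaces the convexity that the Horn ensemble lacks. It leads to our main result.

\begin{theorem}\label{thm:Horn}
Assume that at most two of $\mu_1,\ldots,\mu_k$ fail to be gapless. For every $T>0$ there is a tracial state $\tau_T$ on $\C\langle X_1,\ldots,X_k\rangle$, depending only on $T$ and the $\mu_i$, such that for every polynomial $w$ and every $\eps>0$,
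\[
\limsup_{N\to\infty}\frac1{N^2}\log\P\big(|\tr w(A)-\tau_T(w)|>\eps\big)<0.
\]
\end{theorem}

\begin{theorem}\label{thm:YM}
There is a universal constant $\eps_0>0$ with the following property. Let $C_i$ be the class of $\exp(\mathrm i\operatorname{diag}\alpha^i)$. Assume that $T\leq\eps_0$, that $kR\leq\eps_0$, and that at most two of the $\mu_i$ fail to be gapless. Then for every loop $\ell$ drawn in a finite graph on $\Sigma$, the Wilson loop $\tr(H_\ell)$ converges in probability to a constant, which depends on the boundary conditions only through $\mu_1,\ldots,\mu_k$.
\end{theorem}

On a pair of pants, only one boundary condition has to be gapless. Theorem \ref{thm:YM} is not a perturbative statement: the strength of the interaction between the holes is $R^2/T$, which can be arbitrarily large. We do not treat large areas, large boundary angles, or three spectra with gaps, and we obtain no closed formula for the limits.

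Here is the idea of the proof of Theorem \ref{thm:Horn}. Theorem \ref{thm:transport} prevents two phases from being separated by a free energy barrier. They could still be joined by a direction in which the free energy is flat. Such a direction corresponds to a holomorphic $1$-form in the large $N$ limit, and Section \ref{sec:Liouville} shows that these forms vanish. This is the only place where the absence of gaps is used.

\subsection{Related works}

\subsubsection{Yang--Mills theory}

The master field was constructed on the plane in \cite{AS,Lev2} and on the sphere in \cite{DN}. In positive genus, loops contained in a disk were treated by Dahlqvist and Lemoine \cite{DL}, with rates for simple loops in \cite{Lem}. All loops on the torus were treated in \cite{DL2}. Dahlqvist \cite{Dah} recently settled the case of higher genus, building on work of Magee \cite{Mag}. With boundary conditions, there are formulas at finite $N$ for Wilson loop expectations \cite{Lev3} and positive formulas for partition functions \cite{FGLT}. We know of no earlier non-perturbative limit theorem for general loops on a sphere with three or more constrained holes. The link with products of orbits goes back to Jeffrey \cite{Jef}. We implement it through the Kashiwara--Vergne equations, following \cite{AT}.

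\subsubsection{Matrix integrals and Horn's problem}

Convergence of multi-matrix models is classical at small coupling \cite{CGM,GN} and for convex potentials \cite{GS}. In particular, \cite{CGM} covers \eqref{eq:Horn} when $R^2/T$ is small. Tree-like interactions can be studied through the Itzykson--Zuber integral \cite{GZ,Gui}. For the spectrum of a sum of two randomly rotated matrices, large deviation estimates are proved in \cite{BGH}, and a large deviation principle in \cite{NS}. These describe the probability of a spectrum, but not the matrices which realize it. We use Voiculescu's liberation derivation \cite{Voi}, and the weighted norm in Lemma \ref{lem:block} is modelled on the perturbative arguments of \cite{CGM,GN}.

\subsubsection{K\"ahler geometry}

The complex symbol $A+\Phi_\psi$ of Section \ref{sec:transport} is an instance of the description of K\"ahler potentials by graphs in a complexified phase space, due to Semmes and Donaldson \cite{Sem,Don}. For torus actions, the relation between moment maps and optimal transport is developed in \cite{BW}. We rely on theorems of Berman \cite{Bm} and Berndtsson \cite{Bd}, recalled where they are used. Trading a drift for a change of diffusion matrix, as in Section \ref{sec:coex}, is the idea behind Stein kernels \cite{LNP}.

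\tableofcontents

\section{Preliminary tools}

Throughout, $n=N^2$, and $C$ denotes constants independent of $N$.

\subsection{Calculus on orbits}\label{sec:calc}

We drop the index $i$ when we work in one factor of $Y$. Write $A=U\operatorname{diag}(\alpha)U^*$ and $E_{ab}=Ue_{ab}U^*$, where the $e_{ab}$ are the matrix units. Let $X_{ab}=\Tr(XE_{ba})$ be the entries of a matrix $X$ in the eigenbasis. Let $D_{ab}$ be the complex left-invariant vector field on $\U(N)$ associated with $e_{ab}$. Thus $D_{ab}E_{cd}=[E_{ab},E_{cd}]$ and $\overline{D_{ab}}=-D_{ba}$.

A \emph{root} is a pair $r=(a,b)$, in one of the $k$ factors, such that $\alpha_{ab}:=\alpha_a-\alpha_b>0$. The vectors $Z_r=D_{ab}/\sqrt{N\alpha_{ab}}$ form a unitary frame of type $(1,0)$ for the Kirillov--Kostant--Souriau K\"ahler structure of $Y$. For a real function $\psi$, we let $\sH\psi$ be the Hermitian matrix $\partial\bar\partial\psi(Z_r,\bar Z_{r'})$. In each factor we set
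\begin{equation}\label{eq:Phi}
\Phi_\psi=-\frac1N\sum_{\alpha_{ab}>0}(D_{ab}\psi)E_{ba},\qquad A^\psi=A+\tfrac12(\Phi_\psi+\Phi_\psi^*).
\end{equation}
The matrix $\Phi_\psi$ is strictly lower triangular in the eigenbasis, and $\Phi_\psi-\Phi_\psi^*$ is the gradient of $\psi$ on the group. Hence $M(\Phi_\psi)$ is Hermitian if $\psi$ is invariant under simultaneous conjugation.

The real operator
\[
\cL=\Re\sum_re^H\bar Z_re^{-H}Z_r
\]
is symmetric in $L^2(\P)$. Its Dirichlet form is $\E[\Gamma(\psi)]$, where $\Gamma(\psi)=\sum_r|Z_r\psi|^2$. From the definitions,
\begin{equation}\label{eq:compare}
\tfrac12|\nabla\psi|^2=|\Phi_\psi|^2\leq2R\,\Gamma(\psi).
\end{equation}
Let $G$ be a real function of Hermitian tuples, with Euclidean gradient $(g_i)$. Then $D_{ba}G=N\alpha_{ab}g_{ab}$, so that
\begin{equation}\label{eq:drift}
\sum_r\bar Z_rG\,Z_r\psi=N\sum_i\Tr(g_i\Phi_{\psi,i}).
\end{equation}
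We apply this to $G=H$ and use $\Tr\sH\psi=\sum_r\bar Z_rZ_r\psi$. For invariant $\psi$ we get
\begin{equation}\label{eq:square}
\Tr\sH\psi-H(A^\psi)+H(A)=\cL\psi-\frac1{2T}|M(\Phi_\psi)|^2.
\end{equation}

\subsection{Averages of plurisubharmonic functions}

Let $\Fl_m$ be the manifold of complete flags $(F^j)$ in $\C^m$. An orthonormal basis gives a dense chart, in which a flag is spanned by the columns $z_1,\ldots,z_m$ of a lower unipotent matrix $z$. Let $\kappa_j(z)\geq0$ be the logarithm of the squared length of $z_1\wedge\cdots\wedge z_j$, and let $\kappa=\sum_j\kappa_j$. A change of chart adds a pluriharmonic function to $\kappa_j$. The invariant probability measure $dF$ is proportional to $e^{-2\kappa}dz$. By the Gindikin--Karpelevich formula \cite[Ch.~IV]{Hel}, $\int e^{-(1+c)\kappa}dz$ is proportional to $c^{-m(m-1)/2}$ for $c>0$.

Given $\theta_1,\ldots,\theta_{m-1}\geq0$, a continuous function $\varphi$ is \emph{$\theta$-psh} if $\varphi+\sum_j\theta_j\kappa_j$ is plurisubharmonic in every chart. We put $|\theta|=\sum_j\theta_j$.

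\begin{lemma}\label{lem:exp}
If $\varphi$ is $\theta$-psh and all $\theta_j\leq\frac12$, then $\int e^{\max\varphi-\varphi}dF\leq2^{m(m-1)/2}$.
\end{lemma}

\begin{proof}
Center the chart at a maximum of $\varphi$. For $t\in\C$, let $t\cdot z$ have entries $t^{b-a}z_{ba}$. This extends to a holomorphic action of $\C^*$ on $\Fl_m$. The weights
\[
\phi_t(z)=(\varphi+\tfrac12\kappa)(t\cdot z)+\tfrac32\kappa(z),\qquad t\neq0,
\]
define metrics on the anticanonical bundle, and they are plurisubharmonic in $(t,z)$. Berndtsson's theorem \cite[Thm.~1.1]{Bd} states that for such a family on a Fano manifold, $-\log\int e^{-\phi_t}dz$ is subharmonic in $t$. Here this function is radial, and it is continuous at $t=0$ by dominated convergence. It is therefore nondecreasing in $|t|$. Comparing $t=1$ with $t=0$ gives $\int e^{-\varphi-2\kappa}dz\leq e^{-\max\varphi}\int e^{-3\kappa/2}dz$.
\end{proof}

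A spectral gap produces a large $\theta_j$. The next lemma spreads it over many indices.

\begin{lemma}\label{lem:split}
Let $m\geq2$, let $\varphi$ be $\theta$-psh, and let $\varphi_j(F)$ be the maximum of $\varphi$ over the flags with the same $j$-th subspace as $F$. Let $J$ be the set of integers in $[m/3,2m/3]$. For every probability measure $\nu$ on $\Fl_m$,
\[
\frac1{\#J}\sum_{j\in J}\int(\max\varphi-\varphi_j)\,d\nu\leq\frac{8|\theta|}m\big(\Ent(\nu\mid dF)+m^2\big).
\]
\end{lemma}

\begin{proof}
If $|\theta|=0$ then $\varphi$ is constant, so assume $|\theta|>0$. Fix $F^j$, and center the chart at a flag which achieves $\varphi_j$. Parametrize the Grassmannian by $z=\left(\begin{smallmatrix}1&0\\Z&1\end{smallmatrix}\right)$. Then $\kappa_j(z)=\log\det(1+Z^*Z)$. Each $\kappa_l(z)$ is the same expression for a submatrix of $Z$, so $\kappa_l(z)\leq\kappa_j(z)$. Thus $\varphi_j+|\theta|\kappa_j$ lies above the plurisubharmonic function $\varphi(z)+\sum_l\theta_l\kappa_l(z)$, with equality at $Z=0$. It therefore satisfies the sub-mean inequality at every point, and is plurisubharmonic.

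Lemma \ref{lem:exp} now applies to $(2|\theta|)^{-1}\sum_{j\in J}(\varphi_j-\max\varphi)$, whose maximum is $0$. We conclude from $\int h\,d\nu\leq\Ent(\nu\mid dF)+\log\int e^hdF$ and $\#J\geq m/4$.
\end{proof}

Suppose that the spectra are rational, and let $L$ be a positive integer such that all $LN\alpha^i_a$ are integers. Let $V$ be the irreducible representation of $\U(N)^k$ with highest weight $LN\alpha$, and let $v$ be a unit highest weight vector. For $s\in V$ put $f_s(U)=(Uv,s)$, where the Hermitian product is linear in $s$.

\begin{proposition}\label{prop:Green}
If $\mathcal I(\nu)\leq C_1n$ and $s\neq0$, the function $\varphi=\frac1L\log|f_s|^2$ satisfies $\max\varphi\leq\int\varphi\,d\nu+C_2n$, where $C_2$ depends only on $k,R,C_1$.
\end{proposition}

\begin{proof}
Lift $\nu$ to $\U(N)^k$. By monotone convergence, we may replace $\varphi$ by its maximum with a constant. For a partition $\mathcal P$ of each of the $k$ index sets into intervals, let $\varphi_{\mathcal P}(U)$ be the maximum of $\varphi$ on $U\prod_{I\in\mathcal P}\U(I)$. The coarsest partition gives $\max\varphi$ and the finest gives $\varphi$.

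Take $I\in\mathcal P$ of size $m\geq2$, and maximize over the other blocks only. On each coset of $\SU(I)$ we obtain a $\theta$-psh function on $\Fl_m$. Here $|\theta|=Nw_I$, where $w_I$ is the oscillation of $\alpha$ on $I$.

For the metric $\Tr(X^*X)$, the group $\SU(m)$ has dimension $d=m^2-1$ and Ricci curvature $m/2$. By the dimensional logarithmic Sobolev inequality \cite[Thm.~6.8.1]{BGL}, a measure on it with Fisher information $\mathcal I$ has entropy at most $\frac d2\log(1+\frac{2\mathcal I}{md})$. In this metric, the conditional measures of $\nu$ on the cosets have mean Fisher information at most $C_1N^3$. By concavity, their mean entropy is at most $Cm^2\log(eN/m)$.

Now cut $I$ at a uniformly random point of its middle third. By Lemma \ref{lem:split}, this decreases $\int\varphi_{\mathcal P}d\nu$ on average by at most $CNw_Im\log(eN/m)$. Start from the coarsest partition and cut all blocks, generation after generation. In generation $j$ we have $m\leq(2/3)^jN$ and $\sum_Iw_I\leq2kR$. The total decrease is at most $Cn\sum_j(1+j)(2/3)^j$.
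\end{proof}

\section{Proof of Theorem \ref{thm:transport}}\label{sec:transport}

In this section $N$ is fixed and $L\to\infty$. The terms $O(1/L)$ may depend on $N$ and $\psi$.

\begin{proof}[Proof of Theorem \ref{thm:transport}]
For $y\in Y$ represented by $U$, put $v_y=Uv$, which is defined up to a phase. Set
\[
Q=\int v_yv_y^*e^{-L\psi(y)}\m(dy),\qquad\Pi(dy)=Q^{-1/2}v_yv_y^*Q^{-1/2}e^{-L\psi(y)}\m(dy).
\]
Then $\Pi$ is a positive operator-valued measure of total mass $\mathrm{Id}_V$, and $\beta_L=\Tr\Pi/\dim V$ is a probability measure. We write $\Pi(h)=\int h\,d\Pi$.

\emph{The limit of $\beta_L$.} Since $v$ is a highest weight vector, $\bar Z_rf_s=0$. By the Borel--Weil theorem, the $f_s$ are the holomorphic sections of a line bundle whose curvature is $L$ times the K\"ahler form. The density of $\beta_L$ is the normalized Bergman function
\[
\frac1{\dim V}\sup\Big\{|f_s(y)|^2e^{-L\psi(y)}:\int|f_s|^2e^{-L\psi}d\m=1\Big\}.
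\]
Berman's local holomorphic Morse inequalities \cite[\S4]{Bm} state that this density is bounded uniformly in $L$, and that its upper limit is pointwise at most $\mathbf 1_{\{1+\sH\psi>0\}}\det(1+\sH\psi)$.

For $s$ as in the supremum, Jensen's inequality gives $\int\log(|f_s|^2e^{-L\psi})d\nu\leq\Ent(\nu\mid\m)$. By Proposition \ref{prop:Green}, $\frac1L\log|f_s|^2\leq\int\psi\,d\nu+C_2n+O(1/L)$ everywhere. So the density tends to $0$ outside $\cC$. By Fatou's lemma, every limit point of $\beta_L$ is at most $\mathbf 1_\cC\det(1+\sH\psi)\m$.

\emph{The Lie algebra action.} Let $X$ be a tuple of Hermitian matrices, and let $\hat X$ be its action on $V$ divided by $LN$. This is a self-adjoint operator. Expanding $X$ in the eigenbases gives
\[
f_{\hat Xs}=\sum_i\Tr(X_iA_i)f_s-\frac1{LN}\sum_{r=(a,b)}X_{ab}D_{ab}f_s.
\]
Multiply by $\bar f_{s'}he^{-L\psi}$, with $h$ smooth, and integrate by parts on the group. Since $D_{ab}\bar f_{s'}=0$ for every root, we obtain
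\begin{equation}\label{eq:Toeplitz}
\Pi(h)\,Q^{1/2}\hat XQ^{-1/2}=\Pi(h\varsigma_X)+O(1/L),\qquad\varsigma_X=\sum_i\Tr\big(X_i(A_i+\Phi_{\psi,i})\big),
\end{equation}
in operator norm. Note that $\Re\varsigma_X=\sum_i\Tr(X_iA_i^\psi)$.

Take $h=1$ and pass to self-adjoint parts. This gives $\cosh(\frac12\operatorname{ad}\log Q)\hat X=\Pi(\Re\varsigma_X)+O(1/L)$. Since $1/\cosh(x/2)=\int_\R e^{\mathrm itx}\frac{dt}{\cosh\pi t}$, it follows that
\begin{equation}\label{eq:sech}
\hat X=\int_\R Q^{\mathrm it}\,\Pi(\Re\varsigma_X)\,Q^{-\mathrm it}\frac{dt}{\cosh\pi t}+O(1/L).
\end{equation}

\emph{The coupling.} Consider the probability measure
\[
\m(dx)\int_\R\big(v_x,Q^{\mathrm it}\Pi(dy)Q^{-\mathrm it}v_x\big)\frac{dt}{\cosh\pi t}
\]
on $Y\times Y$. Its first marginal is $\m$, and its second is $\beta_L$ by Schur orthogonality. Let the law of $(A,B)$ be a limit point as $L\to\infty$. Since $(v_x,\hat Xv_x)=\sum_i\Tr(X_ix_i)$, Equation \eqref{eq:sech} gives $\E[B^\psi\mid A]=A$.

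Finally, take $X_1=\cdots=X_k$. Then $\varsigma_X(y)=\Tr(X_1M(y^\psi))$ is real. Applying \eqref{eq:Toeplitz} twice gives
\[
\int\varsigma_X^2\,d\beta_L=\frac{\Tr(\hat X^2)}{\dim V}+O(1/L).
\]
The main term does not depend on $\psi$, and $\beta_L=\m$ when $\psi=0$. Hence $\Tr(X_1M(B^\psi))$ has the same second moment as its conditional expectation $\Tr(X_1M(A))$. The two are therefore equal almost surely.
\end{proof}

From now on $G=N\Tr w(A)$, where $w$ is a self-adjoint polynomial. We will use the theorem in the following form.

\begin{corollary}\label{cor:master}
Let $\psi,\nu,\cC$ be as in Theorem \ref{thm:transport}, and let $t\geq0$. Let $\sS$ be a field of Hermitian matrices indexed by the roots, with $\|\sS\|\leq\frac12$, and let $b:Y\to M_N(\C)$. Then, under $\P$,
\[
\E[e^{tG}]\leq\E\Big[\mathbf 1_\cC\exp\Big(tG+CtN|\Phi_\psi|+\cL\psi+\Tr(\sS\sH\psi)-\langle b,M(\Phi_\psi)\rangle+\Tr\sS^2+\tfrac T2|b|^2\Big)\Big],
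\]
where $C$ depends only on $w,k,R$.
\end{corollary}

\begin{proof}
For $x,y\in Y$, Taylor's formula gives $G(x)\geq G(y)+\langle g(y),x-y\rangle-C|x-y|^2$. Since $|x|=|y|$, we have $|x-y|^2=-2\langle y,x-y\rangle$. Thus $G$ is the restriction to $Y$ of a supremum $\tilde G$ of affine functions with slopes at most $CN$. By conditional Jensen's inequality in Theorem \ref{thm:transport},
\[
\int e^{tG-H}d\m\leq\int_\cC e^{t\tilde G(y^\psi)-H(y^\psi)}\det(1+\sH\psi)\,\m(dy).
\]
We have $\tilde G(y^\psi)\leq G(y)+CN|\Phi_\psi|$. Concavity of $\log\det$ gives
\[
\log\det(1+\sH\psi)\leq\Tr((1+\sS)\sH\psi)+\Tr(\sS-\log(1+\sS)),
\]
and the last term is at most $\Tr\sS^2$. It remains to use \eqref{eq:square} and $-\frac1{2T}|M|^2\leq-\langle b,M\rangle+\frac T2|b|^2$.
\end{proof}

\section{A Liouville theorem}\label{sec:Liouville}

\subsection{Stationary laws}

Let $\cD_1,\ldots,\cD_k$ be copies of the algebra of Riemann integrable functions on $[0,1]$, and let $\cA$ be their unital algebraic free product. In $\cA$ we write $A_i=q_i\in\cD_i$ and $S_i=\frac1T\sum_{j\neq i}A_j$. A \emph{law} is a tracial state $\tau$ on $\cA$ such that $|\tau(f_1\cdots f_m)|\leq\prod_j\|f_j\|_\infty$ for all $f_j\in\bigcup_i\cD_i$. Laws form a compact space for pointwise convergence.

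Let $\delta_i:\cA\to\cA\otimes\cA$ be the derivation such that $\delta_if=1\otimes f-f\otimes1$ on $\cD_i$, and $\delta_i=0$ on the other $\cD_j$. We call a law \emph{stationary} if it restricts to Lebesgue measure on each $\cD_i$ and satisfies the Schwinger--Dyson equations
\begin{equation}\label{eq:SD}
\Theta_{i,z}(\tau):=\tau\otimes\tau(\delta_iz)-\tau(z[A_i,S_i])=0,\qquad z\in\cA,\quad1\leq i\leq k.
\end{equation}

Fix $i$, drop it from the notation, and write $\delta z=\sum z'\otimes z''$. Let $P_I\in\cD$ be the indicator of an interval $I$. We write $I<J$ when $I$ lies strictly to the left of $J$. For disjoint intervals $I,J$ and $x,y\in\cA$, define
\begin{equation}\label{eq:xi}
\begin{split}
\xi_{IJ}(x\otimes y)={}&\sum\tau(P_Ix'')\,x'P_Jy+\sum\tau(P_Jy')\,xP_Iy''\\
&+x\big(\tau(P_I)P_J-\tau(P_J)P_I-P_I[A,S]P_J\big)y.
\end{split}
\end{equation}
For $I<J$ this is the large $N$ form of an antiholomorphic divergence, as we will see in \eqref{eq:div}. The aim of this section is the following result.

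\begin{proposition}\label{prop:Liouville}
Assume that at most two of the $\mu_i$ fail to be gapless, and let $\tau$ be stationary. Let $\Phi_1,\ldots,\Phi_k\in L^2(\tau)$ have sum zero. Suppose that in each factor $i$, for all $I<J$ and $x,y\in\cA$,
\[
P_I\Phi_iP_J=0,\qquad\tau(\Phi_i\,\xi_{IJ}(x\otimes y))=0,
\]
and that $\tau(\Phi_if)=0$ for $f\in\cD_i$. Then all the $\Phi_i$ vanish.
\end{proposition}

We work in the von Neumann algebra of $\tau$. The map $\delta_{IJ}z=\sum z'P_J\otimes P_Iz''$ is a derivation. Expanding \eqref{eq:SD} for the element $P_JyzxP_I$ gives
\begin{equation}\label{eq:adjoint}
\tau\big(z\,\xi_{IJ}(x\otimes y)\big)=-\tau\otimes\tau\big(y(\delta_{IJ}z)x\big).
\end{equation}
In particular, $\delta_{IJ}$ is closable from $L^2(\tau)$ to $L^2(\tau\otimes\tau)$.

In \eqref{eq:SD} we may also replace $\delta$ by the derivation $\tilde\delta z=\delta z+z\otimes1-1\otimes z$. It vanishes on $\cD$, and it equals $z\otimes1-1\otimes z$ on the other $\cD_j$.

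\subsection{Small spectral blocks}

In this subsection $q$ satisfies \eqref{eq:reg} at $x_0$, and $p\in\cD$ is the indicator of the block $(x_0-\eps,x_0+\eps)$. We first show that the field created by the other matrices is almost scalar on this block.

\begin{lemma}\label{lem:scalar}
There are real numbers $v_\eps$ such that $\|pSp-v_\eps p\|\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Let $g(x)=\mathbf 1_{x\geq x_0+\eps}/(x-x_0)$, viewed in $\cD$. Then $gp=0$, $\|g\|\leq1/\eps$ and $\tau(g)\to\infty$. Subtract from $S$ the bounded scalar $v_\eps=\tau(Sg)/\tau(g)$, so that $\tau(Sg)=0$. Put $s=pSp$ and $A^\circ=A-q(x_0)$. Since $\tilde\delta s=pS\otimes p-p\otimes Sp$, Equation \eqref{eq:SD} for $z=s^jSg$, $j\geq1$, reads
\[
\tau(g)\tau(s^{j+1})=\tau(s^jSgA^\circ S)-\tau(A^\circ s^jSgS)+\sum_{a=0}^{j-1}\tau(ps^a)\tau(ps^{j-1-a}SgS).
\]
We have $\|gA^\circ\|\leq K$, $\|pA^\circ\|\|g\|\leq K$ and $\tau(p)\|g\|\leq2$. Let $\varrho$ be the spectral distribution of $s$ for the normalized trace of the corner $p$. Taking linear combinations of the identities above, we obtain
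\[
\tau(g)\int xh(x)\,\varrho(dx)\leq C\int|h|\,d\varrho+C\iint\Big|\frac{h(x)-h(y)}{x-y}\Big|\varrho(dx)\varrho(dy)
\]
for real polynomials $h$ vanishing at $0$, with $C$ independent of $h$ and $\eps$. By $C^1$ approximation, we may take $h(x)=x|x|^{j-1}$.

Let $M_j=\int|x|^jd\varrho$ and $\eta=C'\tau(g)^{-1/2}$, with $C'$ large. The case $j=1$ gives $M_1\leq\sqrt{M_2}\leq\eta$. For all $j\geq1$ we get
\[
M_{j+1}\leq\eta M_j+\eta^2\sum_{a=0}^{j-1}M_aM_{j-1-a}.
\]
This is the recursion of the Motzkin numbers, so $M_j\leq(3\eta)^j$. Hence $\|s\|\leq3\eta\to0$.
\end{proof}

Let $\cA_p$ be the subalgebra generated by the other $\cD_j$ and by the elements of $\cD$ which are constant on the block. If $I$ and $J$ are disjoint and lie in the block, then $\delta_{IJ}$ vanishes on $\cA_p$.

\begin{lemma}\label{lem:block}
Let $\eps$ be small enough. If $\Phi\in L^2(\tau)$ satisfies $\tau(\Phi\,\xi_{IJ}(x\otimes y))=0$ for all $x,y$ and all $I<J$ in the block, then $\Phi$ lies in the closure of $\cA_p$.
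\end{lemma}

\begin{proof}
By \eqref{eq:adjoint}, the elements of $\cA_p$ satisfy the hypothesis. We may thus assume $\Phi\perp\cA_p$, and prove that $\Phi=0$.

Call \emph{word of degree $m$} a product $z=z_0f_1z_1\cdots f_mz_m$ of contractions, where $z_j\in\cA_p$, $f_j\in p\cD$ and $\tau(f_j)=0$. Words span $\cA$. Put $B=25$, and let $\theta<\infty$ be the supremum of $B^{-m}|\tau(\Phi z)|$ over all words. A contraction $f\in p\cD$ which is not centered can be written $cp+2f^\circ$, with $|c|\leq1$ and $f^\circ$ a centered contraction. Such a letter therefore costs a factor at most $3B$ instead of $B$.

Let $z$ be a word of degree $m\geq1$. Let $\hat z\in\cA\otimes\cA$ be the sum over $j$ of $z$ with $f_j$ replaced by $1\otimes f_j-f_j\otimes1$. Partition the block into short intervals, and expand $\sum_{I<J}\xi_{IJ}(\hat z)$ by \eqref{eq:xi}. The letters $z_j$ do not contribute to the first two sums of \eqref{eq:xi}. Up to an error which tends to $0$ in $L^2$ with the mesh, we find three kinds of terms.
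\begin{enumerate}
\item Both derivations act on the same letter $f_j$. It is replaced by $\tau(p)f_j-\tau(f_j)p=\tau(p)f_j$. These terms add up to $m\tau(p)z$.
\item They act on $f_j$ and $f_l$, with $j<l$. The subword $f_jyf_l$ is replaced by
\[
\tau(f_jy)f_l+\tau(yf_l)f_j-\tau(py)f_jf_l-\tau(f_jyf_l)p.
\]
Each trace is at most $\tau(p)$ in modulus. So the pairing with $\Phi$ is at most $6\tau(p)\theta B^{m-(l-j)}$.
\item The letter $f_j$ is replaced by $[f_j,W]$, where $W=\sum_{I<J}P_I[A,s]P_J$ and $s=pSp-v_\eps p$. Up to the same error, we may replace $A$ by a step function with values $a_1\geq a_2\geq\cdots$ on the intervals. Then $W=\sum_c(a_c-a_{c+1})e_cs(p-e_c)$, where $e_c$ is the indicator of the first $c$ intervals. The coefficients add up to at most $K\tau(p)$, and $s\in\cA_p$. So the pairing with $\Phi$ is at most $18K\|s\|\tau(p)\theta B^{m+1}$.
\end{enumerate}
The whole sum pairs to zero with $\Phi$. Dividing by $m\tau(p)B^m$ gives
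\[
\theta\leq\Big(\frac6{B-1}+18KB\|s\|\Big)\theta.
\]
By Lemma \ref{lem:scalar}, the factor is less than $1$ for small $\eps$. Hence $\theta=0$.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $\Phi=\Phi_i$ be as in Proposition \ref{prop:Liouville}, and let $\eps$ be small enough. Then $p\Phi p=0$. Moreover, split the block into $I<J$ of positive lengths. If $z$ lies in the closure of $\cA_p$ and $P_Iz=0$, then $P_Jz=0$.
\end{lemma}

\begin{proof}
Write $e=P_I$ and $e'=P_J$. The closable derivation $\delta_{JI}$ vanishes on $\cA_p$, and $\delta_{JI}e'=-\delta_{JI}e=e\otimes e'$. Applying its closure to $ez=0$ gives $e\otimes e'z=0$, which is the second claim.

By Lemma \ref{lem:block}, we may also apply it to $e\Phi e'=0$. This gives $e\Phi e\otimes e'=e\otimes e'\Phi e'$. Since $\tau(e'\Phi)=0$, taking the trace in the second factor yields $e\Phi e=0$. Now let $e$ increase to $p$.
\end{proof}

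\subsection{Proof of Proposition \ref{prop:Liouville}}

Suppose first that $\mu_i$ is gapless. Then every point of $(0,1)$ is the center of arbitrarily small blocks to which Lemmas \ref{lem:block} and \ref{lem:zero} apply. Assume that the compression of $\Phi_i$ to $(a,b)$ vanishes, and let $(c,d)$ be such a block with $a<c<b<d$. By triangularity, the only part of the compression to $(a,d)$ which might be nonzero is $P_{(b,d)}z$, where $z=\Phi_iP_{(a,c)}$. But $z$ lies in the closure of $\cA_p$ and $P_{(c,b)}z=0$, so this part vanishes by Lemma \ref{lem:zero}. By a finite covering, the compression of $\Phi_i$ to every compact subinterval of $(0,1)$ vanishes. Hence $\Phi_i=0$.

We are left with two indices, say $1$ and $2$, and $\Phi=\Phi_1=-\Phi_2$. Let $E_t\in\cD_1$ and $E'_t\in\cD_2$ be the indicators of $(t,1]$ and $(1-t,1]$. Triangularity gives $\Phi E_t=E_t\Phi E_t$ and $\Phi E'_t=E'_t\Phi E'_t$.

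We claim that $E_t\wedge E'_t=0$; compare \cite[\S12]{Voi}. Drop the index $t$, and put $X=EE'E$ and $y_j=\tau(EX^j)$. The sequence $y_j$ decreases to $y=\tau(E\wedge E')$. The element $z=(1-E)E'X^m$ tends to $0$ in $L^2$ as $m\to\infty$, and
\[
\tau\otimes\tau(\tilde\delta_1z)=(t-y_1)y_m-ty_{m+1}+\sum_{a=0}^{m-1}(y_{a+1}-y_{a+2})y_{m-1-a}\longrightarrow-y^2.
\]
So $y=0$ by \eqref{eq:SD}, as claimed.

The monotone function $q_1$ is differentiable, hence regular, almost everywhere. By Lemma \ref{lem:zero} and Vitali's covering theorem, there are finitely many blocks $(a_1,b_1)<(a_2,b_2)<\cdots$, of total length arbitrarily close to $1$, on which the compression of $\Phi$ vanishes. The projection $r_j=E_{a_j}\wedge E'_{b_j}$ has trace at least $b_j-a_j$. The left support of $\Phi r_j$ lies under both $E_{b_j}$ and $E'_{b_j}$, so $\Phi r_j=0$.

Finally, $r_1\vee\cdots\vee r_j\leq E'_{b_j}$ and $r_{j+1}\leq E_{b_j}$, so these two projections have zero intersection. Hence $\tau(\bigvee_jr_j)=\sum_j\tau(r_j)$, which is arbitrarily close to $1$. Therefore $\Phi=0$.\qed

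\section{Large $N$ asymptotics}

In this section we prove Theorem \ref{thm:Horn}. The functions
\[
\Lambda_N(t)=\frac1n\log\E[e^{tG}]
\]
are convex and uniformly Lipschitz. If the spectra are changed by at most $\eta$ in normalized $\ell^2$ norm, then $G$ and $H$ change by at most $C\eta n$ as functions on $\U(N)^k$. So $\Lambda_N(t)$ changes by at most $C\eta(1+|t|)$. We will show that every limit point of $\Lambda_N$ is differentiable at $0$, and then that the derivative does not depend on the limit point.

\subsection{Absence of phase coexistence}\label{sec:coex}

Here we assume the hypothesis of Theorem \ref{thm:Horn}. By the previous remark, and after enlarging $R$, we may suppose that each spectrum is simple and rational, and that $\alpha^i_a=q_i(a/N)+o(1)$ uniformly. We represent $f\in\cD_i$ by the matrix $\sum_af(a/N)E_{aa}$. Each point of $Y$ then defines a law, through $\tr$. Let $\nu_\sigma$ be the probability measure proportional to $e^{-\sigma G}\P$.

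The next proposition says that a change of order $\sigma$ in the coefficients of $\cL$ makes $\nu_\sigma$ almost invariant.

\begin{proposition}\label{prop:Stein}
Let $\eps>0$. There are fields $\sS=\sS^*$ and $b$, bounded in operator norm uniformly in $N$, such that the operator
\[
\cL_\sigma u=\cL u+\sigma\Tr(\sS\sH u)-\sigma\langle b,M(\Phi_u)\rangle
\]
commutes with simultaneous conjugation and has the following property. For $0<\sigma\leq\sigma_0(\eps)$ and $N\geq N_0(\eps,\sigma)$, we have $\cL_\sigma G=O(N^3)$, and every smooth real $u$ satisfies
\[
\int u\,\cL_\sigma u\,d\nu_\sigma\leq\eps\sigma^2n\int u^2d\nu_\sigma.
\]
\end{proposition}

\begin{proof}
In this proof $C$ may depend on $\eps$.

\emph{Elementary operators.} In one factor, take $I<J$ and $x,y\in\cA$. Sums over $a,b$ will range over $a/N\in I$ and $b/N\in J$. Put
\[
\mathcal Tu=\sum_{a,b}\Tr\big((D_{ba}\Phi_u)\,xE_{ab}y\big).
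\]
For a constant matrix $X$, the function $-N\Tr(X\Phi_u)$ is the derivative of $u$ along the holomorphic vector field generated by $X$. Consequently,
\[
\mathcal Tu=\sum_{a,b}\sum_{c<d}\sqrt{\alpha_{cd}\alpha_{ab}}\;x_{ca}y_{bd}\,(\sH u)_{cd,ab}.
\]
So $\Re\mathcal Tu=\Tr(\sS\sH u)$ for a Hermitian $\sS$ with $\|\sS\|\leq2R\|x\|\|y\|$.

We have $D_{ba}z=\sum z'E_{ba}z''$ for $z\in\cA$, as well as $D_{ba}H=N[A,S]_{ab}$ and $\sum_{a,b}E_{ba}zE_{ab}=\Tr(P_Iz)P_J$. The Leibniz rule gives
\begin{equation}\label{eq:div}
\frac1N\sum_{a,b}e^HD_{ba}\big(e^{-H}xE_{ab}y\big)=\xi_{IJ}(x\otimes y)+o(1)
\end{equation}
in operator norm. The error comes only from replacing $\alpha_a$ by $q(a/N)$. Hence
\begin{equation}\label{eq:T}
\mathcal Tu=\sum_{a,b}e^HD_{ba}\big(e^{-H}\Tr(\Phi_uxE_{ab}y)\big)-N\Tr\big(\Phi_u(\xi_{IJ}(x\otimes y)+o(1))\big).
\end{equation}

\emph{Choice of the fields.} Consider the tuples $(\xi_i+\zeta_i+b)_{i\leq k}$ of the following form. The element $b\in\cA$ does not depend on $i$. In the $i$-th factor, $\xi_i$ is a sum of elements $\xi_{IJ}(x\otimes y)$ with $I<J$, and $\zeta_i$ is a sum of elements of $\cD_i$ and of elements $P_JzP_I$ with $I<J$. Proposition \ref{prop:Liouville} says exactly that these tuples are dense in $L^2(\tau)^k$ for every stationary $\tau$.

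Let $(g_i)\in\cA^k$ be the gradient of $G$. For each stationary law we can thus choose such a tuple for which
\[
\rho:=\sum_i\|g_i-\xi_i-\zeta_i-b\|_{L^2(\tau)}^2<\frac\eps{4R}.
\]
For this choice $\rho$ is a polynomial in finitely many moments of $\tau$, so the inequality persists in a neighborhood. Cover the compact set of stationary laws by finitely many such neighborhoods. Glue the choices with a partition of unity made of smooth functions of finitely many moments. By convexity of the norm, the glued $\rho$ is less than $\eps/4R$ on all stationary laws. It is continuous on the space of all laws.

This defines $b$. We define $\Tr(\sS\sH u)$ as the real part of the corresponding glued sum of operators $\mathcal Tu$.

On the compact set $\{\rho\geq\eps/4R\}$, finitely many of the equations defining stationarity have no common zero. Those which prescribe the restrictions to the $\cD_i$ hold asymptotically on $Y$. So there are finitely many functions $\Theta_j$ of the form \eqref{eq:SD} such that, for large $N$,
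\begin{equation}\label{eq:rho}
\rho\leq\frac\eps{4R}+C\sum_j|\Theta_j|^2\quad\text{on }Y.
\end{equation}

\emph{The inequality.} Integrate by parts, using \eqref{eq:drift}, \eqref{eq:T} and $\Tr(\Phi_{u,i}\zeta_i)=0$. The error terms are bounded by the Cauchy--Schwarz inequality and the estimates
\[
\sum|\Tr(\Phi_uxE_{ab}y)|^2\leq\tfrac CN|\Phi_u|^2,\quad\sum|D_{ba}u|^2\leq2N|\Phi_u|^2,\quad\sum|D_{ba}G|^2\leq CN^3,\quad\sum|D_{ba}\chi|^2\leq\tfrac CN,
\]
where $\chi$ is any fixed smooth function of finitely many moments. With \eqref{eq:compare}, we obtain
\begin{align*}
\int u\,\cL_\sigma u\,d\nu_\sigma&\leq\int\Big(-(1-C\sigma)\Gamma(u)+\sigma N\big(\sqrt\rho+C\sigma+o(1)\big)|u||\Phi_u|\Big)d\nu_\sigma\\
&\leq\int\Big(-(\tfrac12-C\sigma)\Gamma(u)+\sigma^2n\big(2R\rho+C\sigma^2+o(1)\big)u^2\Big)d\nu_\sigma.
\end{align*}
Similarly, $n\Theta_{i,z}=\sum e^HD_{ab}(e^{-H}\Tr(E_{ba}z))+o(n)$, where the sum is now over all pairs of indices. Multiplying by $u^2\overline{\Theta_{i,z}}$ and integrating by parts gives, for large $N$,
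\[
\int|\Theta_j|^2u^2d\nu_\sigma\leq C\int\Big(\frac{|u||\Phi_u|}N+\sigma u^2\Big)d\nu_\sigma\leq C\int\Big(\frac{\Gamma(u)}{\sigma n}+\sigma u^2\Big)d\nu_\sigma.
\]
Together with \eqref{eq:rho}, this yields
\[
\int u\,\cL_\sigma u\,d\nu_\sigma\leq-(\tfrac12-C\sigma)\int\Gamma(u)\,d\nu_\sigma+\sigma^2n\big(\tfrac\eps2+C\sigma\big)\int u^2d\nu_\sigma,
\]
which is enough for small $\sigma$.

It remains to bound $\cL_\sigma G$. Both $D_{ab}A$ and $D_{ba}D_{ab}A$ have rank at most $2$ and norm $\alpha_{ab}$, so $\bar Z_rZ_rG=O(1)$. The matrices $\Phi_G$ and $D_{ba}\Phi_G$ have Hilbert--Schmidt norm $O(\sqrt N)$. Summing over the roots gives $\cL_\sigma G=O(N^3)$.
\end{proof}

\begin{proposition}\label{prop:diff}
Every limit point $\Lambda$ of $\Lambda_N$ is differentiable at $0$.
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1)$, and apply Proposition \ref{prop:Stein} with $\eps=\eta^4$. Take $\sigma\leq1$ small enough, and such that $\|\sigma\sS\|\leq\frac12$. Then $\cL_\sigma$ is elliptic. Put $\gamma=2\eps\sigma^2n$ and
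\[
u=\gamma(\gamma-\cL_\sigma)^{-1}e^{\sigma G/2},\qquad\psi=\frac{\log u}{\eta\sigma}.
\]
The function $u$ is smooth, positive and invariant.

Pair the equation $(\gamma-\cL_\sigma)u=\gamma e^{\sigma G/2}$ with $u$ in $L^2(\nu_\sigma)$. By Proposition \ref{prop:Stein},
\[
\|u\|_{L^2(\nu_\sigma)}\leq2\|e^{\sigma G/2}\|_{L^2(\nu_\sigma)}=2e^{-n\Lambda_N(-\sigma)/2}.
\]
Hence $\int\log u\,d\nu_\sigma\leq\log2-\frac n2\Lambda_N(-\sigma)$. On the other hand, $\gamma(\gamma-\cL_\sigma)^{-1}$ is a Markov operator, so Jensen's inequality gives
\[
\log u\geq\frac\sigma2\Big(G-\frac{\sup|\cL_\sigma G|}\gamma\Big)=\frac\sigma2G-o(n).
\]
Define $\cC$ with $\nu=\nu_\sigma$. We have $\mathcal I(\nu_\sigma)\leq C_1n$, with $C_1$ independent of $\sigma$ and $\eta$. The last two bounds show that
\begin{equation}\label{eq:contact}
\frac Gn\leq-\frac{\Lambda_N(-\sigma)}\sigma+2C_2\eta+o(1)\quad\text{on }\cC.
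\end{equation}

Since $\cL_\sigma u\leq\gamma u$, the chain rule and \eqref{eq:compare} give
\[
\cL_\sigma\psi\leq\frac\gamma{\eta\sigma}-\frac{\eta\sigma}2\Gamma(\psi)\leq2\eta^3\sigma n-\frac{\eta\sigma}{4R}|\Phi_\psi|^2.
\]
For $t=\eta^2\sigma$, completing the square gives $CtN|\Phi_\psi|+\cL_\sigma\psi\leq C'\eta tn$, with $C'$ independent of $\eta$ and $\sigma$. We insert this and \eqref{eq:contact} in Corollary \ref{cor:master}, with the fields $\sigma\sS$ and $\sigma b$. Letting $N\to\infty$ along the subsequence, we find
\[
\frac{\Lambda(t)}t\leq\frac{\Lambda(-\sigma)}{-\sigma}+(2C_2+C')\eta+C_\eta\sigma.
\]
Let $\sigma\to0$, and then $\eta\to0$. We obtain $\Lambda'(0+)\leq\Lambda'(0-)$, and the reverse inequality holds by convexity.
\end{proof}

\subsection{Independence of the subsequence}

To compare different values of $N$ we use atomic spectra, for which $\cL$ has polynomial coefficients. No assumption on gaps is needed here.

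\begin{proposition}\label{prop:atomic}
Let the $q_i$ be step functions with rational values and steps of positive length, and let $\alpha^i_a=q_i(a/N)$. There is a number $g$ such that $\liminf_N\Lambda_N(t)\geq tg$ for all $t\in\R$.
\end{proposition}

\begin{proof}
Let $z$ be a product of $m$ spectral projections of the $A_i$. We compute $\cL\tr z$ with the rules that gave \eqref{eq:div}. The result is a polynomial in traces of such products, with coefficients independent of $N$. The drift contributes $O(m)$ traces of products of length at most $m+3$. The second order part cuts the cyclic word in two places. It contributes terms $\tr z_1\tr z_2$ with lengths at most $m+2$, and each given length occurs $O(m)$ times. All these terms have bounded coefficients.

Moreover, $\Gamma$ is $O(N^{-2})$ on any fixed polynomial in normalized traces. Integrating by parts, we get $\E|\cL\tr z|^2=O(N^{-2})$. So along some subsequence there are points of $Y$ whose moments converge to a limit $\tau$ at which all the polynomials $\cL\tr z$ vanish. Take direct sums of copies of these points, and correct the multiplicities by perturbations of small relative rank. We obtain points $A(0)\in Y$ whose moments converge to $\tau$ along the \emph{full} sequence.

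Let $A(s)$ be the diffusion with generator $\cL$ started from $A(0)$. We claim that it stays near $\tau$ for bounded times. Let
\[
d_m(s)=\limsup_{N\to\infty}\E\Big[\max_z\sup_{r\leq s}|\tr z(A(r))-\tau(z)|\Big]\leq2,
\]
where $z$ runs over products of length at most $m$. The martingale terms in It\^o's formula are $O(1/N)$, so $d_m(s)\leq Cm\int_0^s\sum_{j\leq m+3}d_j(r)\,dr$. The series $D(s,x)=\sum_md_m(s)x^m$ therefore satisfies
\[
D(s,x)\leq\frac C{x'-x}\int_0^sD(r,x')\,dr,\qquad\tfrac14\leq x<x'\leq\tfrac12.
\]
Iterating $j$ times with equal steps gives $D(s,\frac14)\leq4(4Cjs)^j/j!$. This tends to $0$ as $j\to\infty$ if $s<1/(4eC)$. Repeating the argument on successive time intervals shows that all the $d_m$ vanish identically.

Next we need a bound on the Fisher information. The manifold $Y$ has nonnegative Ricci curvature and diameter $O(N)$. By Wang's Harnack inequality \cite[Thm.~5.6.1]{BGL}, its heat kernel at time $1$ is at most $e^{Cn}$ with respect to $\m$. Since $\Gamma(H)\leq Cn$ and $H\leq Cn$, Girsanov's theorem shows that the law of $A(1)$ has entropy at most $Cn$ relative to $\P$. By entropy dissipation and \eqref{eq:compare}, there is a time in $[1,2]$ at which the law $\nu$ of the diffusion satisfies $\mathcal I(\nu)\leq C_1n$.

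Put $g=\tau(w)$. For $s,\eta>0$ set $\bar G=\frac1s\int_0^se^{r\cL}G\,dr$ and $\psi=\bar G/\eta$. Then $\cL\psi\leq Cn/(\eta s)$, and $\int\bar G\,d\nu=n(g+o(1))$ by the claim. Corollary \ref{cor:master}, with $t=0$, $\sS=0$ and $b=0$, gives $\P(\cC)\geq e^{-Cn/(\eta s)}$. On $\cC$ we have $\bar G\leq n(g+C_2\eta+o(1))$. By Jensen's inequality and the invariance of $\P$, for $t<0$,
\[
\Lambda_N(t)\geq\frac1n\log\E[e^{t\bar G}]\geq t(g+C_2\eta)-\frac C{\eta s}-o(1).
\]
Let $N\to\infty$, then $s\to\infty$, then $\eta\to0$. For $t>0$, replace $w$ by $-w$ and keep the same $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Horn}]
It suffices to treat self-adjoint $w$. Approximate the $q_i$ in $L^2$ by rational step functions. Proposition \ref{prop:atomic} gives a bounded sequence of numbers; let $g$ be a limit point. It depends only on $w$, $T$ and the $\mu_i$. By the remark opening this section, every limit point $\Lambda$ of $\Lambda_N$ satisfies $\Lambda(t)\geq tg$ for all $t$. By Proposition \ref{prop:diff}, $\Lambda'(0)=g$.

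Take a subsequence which realizes the upper limit in the theorem, with $\tau_T(w)=g$, and along which $\Lambda_N$ converges. By Markov's inequality, that upper limit is at most $\max_\pm(\Lambda(\pm t)\mp tg)-t\eps$. This is negative for small $t>0$. Finally, $\tau_T$ is a tracial state because it is the limit of the states $w\mapsto\E[\tr w(A)]$.
\end{proof}

\section{Application to Wilson loops}

In this section we prove Theorem \ref{thm:YM}, by mapping the Horn ensemble to the Yang--Mills measure. For a Hermitian matrix $X$ with eigenvalues $x_a$, set
\[
j(X)=\prod_{a<b}\frac{\sin((x_a-x_b)/2)}{(x_a-x_b)/2}.
\]
In the coordinates $e^{\mathrm iX}$, Haar measure is $c_N^{-1}j(X)^2dX$ for a constant $c_N$. Let $\gamma_t$ be the probability density proportional to $e^{-|X|^2/2t}$. We need two lemmas.

\begin{lemma}\label{lem:heat}
There is a universal $t_0>0$ such that, uniformly for $t\leq t_0$ and $\|X\|\leq1$,
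\[
p_t(e^{\mathrm iX})\,j(X)=c_Ne^{t(N^2-1)/24}\gamma_t(X)(1+o(1)).
\]
\end{lemma}

\begin{proof}
Poisson summation in the character expansion of $p_t$ gives this formula exactly, with $1+o(1)$ replaced by $\det(x_a^b+r_b(x_a))/\det(x_a^b)$. Here $0\leq b<N$ and
\[
r_b(z)=\sum_{l\neq0}(-1)^{l(N-1)}(z+2\pi l)^be^{-2\pi Nl(z+\pi l)/t}.
\]
For $|z|\leq2$ and $t\leq1$ we have $|r_b(z)|\leq(Ce^{-1/t})^N$. By Cauchy's formula, the divided differences of $r_b$ at points of $[-1,1]$ are bounded by twice this quantity.

Take successive divided differences of the rows in both determinants. The matrix in the denominator becomes unipotent. The entries of its inverse are coefficients of Newton polynomials, so they are at most $2^N$. The ratio is thus $\det(1+E)$ with $\|E\|\leq(C'e^{-1/t})^N$.
\end{proof}

\begin{lemma}[after \cite{AT}]\label{lem:KV}
There is a universal $r_0\in(0,1)$ with the following property. Let $\Omega$ be the set of Hermitian tuples $(X_1,\ldots,X_r)$ all of whose terms and partial sums have norm less than $r_0$. There is a smooth injective map $\Psi=(\Psi_1,\ldots,\Psi_r)$ on $\Omega$ such that $\Psi_l$ is unitarily conjugate to $X_l$, and
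\[
e^{\mathrm i\Psi_1}\cdots e^{\mathrm i\Psi_r}=e^{\mathrm i(X_1+\cdots+X_r)},\qquad\operatorname{Jac}\Psi=\frac{j(X_1+\cdots+X_r)}{j(X_1)\cdots j(X_r)}.
\]
Each $\Psi_l$ is a limit of noncommutative polynomials, uniformly in operator norm and in $N$.
\end{lemma}

\begin{proof}
Let $r=2$, $x=\mathrm iX_1$ and $y=\mathrm iX_2$. Dynkin's formula provides Lie series $F_1,F_2$ which solve the first Kashiwara--Vergne equation
\[
x+y-\log(e^ye^x)=(1-e^{-\operatorname{ad}x})F_1+(e^{\operatorname{ad}y}-1)F_2,
\]
and which converge on a universal ball for the operator norm. Put $z_t=t^{-1}\log(e^{tx}e^{ty})$, and consider the vector field $v_t=t^{-1}([x,F_1(tx,ty)],[y,F_2(tx,ty)])$. The equation above is equivalent to $v_tz_t=\partial_tz_t$.

By \cite[Thm.~1]{AT}, on a Lie algebra with an invariant inner product, every solution of the first equation also solves the second one. This means that
\[
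\operatorname{div}v_t=\frac1{2t}\Tr\big(f(t\operatorname{ad}x)+f(t\operatorname{ad}y)-f(t\operatorname{ad}z_t)\big),\qquad f(s)=\frac s2\coth\frac s2-1.
\]
Let $\Psi$ be the flow of $-v_t$ from time $0$ to time $1$. It preserves both conjugacy classes and keeps $z_t$ constant. Since $t\partial_t\log j(tX)=\frac12\Tr f(t\operatorname{ad}\mathrm iX)$, Liouville's formula gives the Jacobian. By Picard iteration, the two conjugating unitaries are uniform limits of polynomials.

For $r>2$, apply this to the pair $(X_1+\cdots+X_{r-1},X_r)$. Conjugate each of $X_1,\ldots,X_{r-1}$ by the first unitary, and then apply the induction hypothesis to these $r-1$ matrices. The Jacobians telescope.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:YM}]
Let $A$ have law $\P$. Let $W_1,\ldots,W_m$ be independent of $A$ and of each other, with densities $\gamma_{t_1},\ldots,\gamma_{t_m}$. Put
\[
B_l=W_l-\frac{t_l}T\big(W_1+\cdots+W_m+M(A)\big).
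\]
Then $M(A)+\sum_lB_l=0$, and $X=(A,B_1,\ldots,B_{m-1})$ has law
\begin{equation}\label{eq:additive}
\frac1{Z'_N}\prod_{l\leq m}\gamma_{t_l}(B_l)\,\m(dA)\prod_{l<m}dB_l,\qquad Z'_N=\int\gamma_T(M(A))\,\m(dA).
\end{equation}
With probability tending to $1$, all terms and partial sums of $X$ have norm at most $2kR+3\sqrt T$. So $X\in\Omega$ with probability tending to $1$, if $\eps_0$ is small enough.

Change variables in \eqref{eq:YM} by $(c_1,\ldots,c_k,l_1,\ldots,l_{m-1})=e^{\mathrm i\Psi(X)}$, for $X\in\Omega$. Then $l_m=e^{\mathrm iB_m}$. Since $\Psi$ preserves every spectrum, its Jacobian is unchanged when some of the spectra are fixed. By Lemmas \ref{lem:heat} and \ref{lem:KV}, all the factors $j(B_l)$ cancel. The pullback of \eqref{eq:YM} to $\Omega$ is thus \eqref{eq:additive} multiplied by
\[
(1+o(1))\,\frac{c_Ne^{T(N^2-1)/24}Z'_N}{Z_N\prod_ij(A_i)}.
\]
The fraction is a constant which does not depend on the graph. When $m=1$, the map $\Psi$ is a bijection of $Y\subset\Omega$, so comparing total masses shows that this constant tends to $1$. Therefore, for every graph, the law of $e^{\mathrm i\Psi(X)}$ is within $o(1)$ of \eqref{eq:YM} in total variation.

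By Theorem \ref{thm:Horn}, the normalized traces of polynomials in $A$ converge in probability to constants. The Gaussian matrices $W_l$ are asymptotically free from $A$ \cite[\S5.4]{AGZ}, so the same holds for polynomials in $X$. By Lemma \ref{lem:KV}, any word in the matrices $e^{\pm\mathrm i\Psi_l(X)}$ is a uniform limit of such polynomials on $\Omega$. Hence $\tr(H_\ell)$ converges in probability to a constant, determined by $\ell$, the areas and $\tau_T$.
\end{proof}

\end{document}
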